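\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\inv}{^{-1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\gpd}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
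\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Amenable groups whose $C^*$-algebras have no Cartan subalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Abelian normal subgroup of a discrete group often gives rise to a Cartan subalgebra of the group $C^*$-algebra. We show that, when no suitable subgroup exists, the $C^*$-algebra of an amenable group may have no Cartan subalgebra at all. The examples include fundamental groups of closed Nil $3$-manifolds, and the failure persists in all nonzero ideals and under stabilization. Among virtually polycyclic groups of Hirsch length at most three with no nontrivial finite normal subgroup, a Cartan subalgebra exists if and only if one arises from a subgroup. The proof combines an index obstruction with the topology of circle fibrations of the sphere. The same obstruction yields a separable unital $\cZ$-stable $C^*$-algebra of finite nuclear dimension which has no Cartan subalgebra, although all of its subquotients satisfy the UCT.
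\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ever since Murray and von Neumann built factors out of group actions, operator algebraists have tried to run the construction backwards: given an algebra, one looks for a commutative subalgebra from which everything else can be recovered by dynamics. For $C^*$-algebras, the subalgebras that make this possible are the Cartan subalgebras of Kumjian \cite{Kum} and Renault \cite{Ren}. Their existence is closely tied to classification. Barlak and Li \cite{BL} proved that a separable nuclear $C^*$-algebra with a Cartan subalgebra satisfies the Universal Coefficient Theorem (UCT), and Li \cite{Li} proved that every classifiable simple $C^*$-algebra has one.

A Cartan subalgebra amounts to a presentation of the algebra by a twist over a topologically principal \'etale groupoid. Many algebras come instead with a groupoid that has a great deal of isotropy, the extreme case being a discrete group $G$. One can often trade such a groupoid for a topologically principal one. Duwenig, Gillaspy, Norton, Reznikoff and Wright \cite{DGNRW} gave conditions under which an Abelian normal subgroupoid $\cS$ generates a Cartan subalgebra; see also \cite{IKRSW, DWZ}. Duwenig, Gillaspy and Norton \cite{DGN} then computed the Weyl groupoids of these \emph{dynamical} Cartan subalgebras. For a group, the answer is $(G/\cS)\ltimes\widehat{\cS}$.

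These results do not say what happens when there is no suitable $\cS$. Li and Renault \cite{LR} showed that the reduced $C^*$-algebras of certain non-amenable groups, such as free groups, have no Cartan subalgebra, by passing to the group von Neumann algebra. For amenable groups that route is closed, since the von Neumann algebra is hyperfinite \cite{Con}. The UCT gives no obstruction either \cite{Tu}. Li and Renault also exhibit homogeneous $C^*$-algebras over spheres with no Cartan subalgebra, but these acquire one after stabilization. Obstructions to having any groupoid model, such as that of \cite{BGP} for $B(H)$, cannot apply to a group $C^*$-algebra. One is led to ask whether the $C^*$-algebra of every countable amenable group has a Cartan subalgebra.

Our first main result, Theorem~\ref{thm:main}, shows that the answer is no. One counterexample is
\[
 G=\langle a,b \mid a^3=b^3=(ab)^{-3}\rangle ,
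\]
the fundamental group of a closed $3$-manifold. It is torsion-free and has a nilpotent subgroup of index three. Another is $H_3(\ZZ)\rtimes\ZZ/4$, where $\ZZ/4$ acts on the Heisenberg group by the Fourier automorphism. For these groups, no nonzero hereditary subalgebra of $C^*(G)\otimes C$ has a Cartan subalgebra, for any separable type~I $C^*$-algebra $C$. The obstruction is invisible in simple quotients: those of $C^*(H_3(\ZZ)\rtimes\ZZ/4)$ are all AF \cite{ELPW}. We know of no earlier amenable example.

Theorem~\ref{thm:main} also gives a converse to the constructions of \cite{DGNRW, DGN} in low dimensions. Let $G$ be virtually polycyclic of Hirsch length at most three, with no nontrivial finite normal subgroup. Then
\[
 C^*(G)\text{ has a Cartan subalgebra}\iff C^*(G)\text{ has a dynamical one}.
\]
Both fail exactly when $G$ is virtually Heisenberg and its holonomy contains a rotation of order $3$, $4$ or $6$.

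Our second main result, Theorem~\ref{thm:Z}, shows that Li's existence theorem does not extend to non-simple algebras. We construct a separable unital type~I $C^*$-algebra $\cE$ such that $\cE\otimes C$ has no Cartan subalgebra whenever $C$ is separable, unital and nuclear with a tracial state. For $C$ the Jiang--Su algebra, we obtain a $\cZ$-stable algebra of finite nuclear dimension, all of whose subquotients satisfy the UCT.

The idea behind both theorems is that a Cartan subalgebra of a deformation of a surface should behave like a real polarization, that is, a fibration of the surface by circles. This analogy is familiar from groupoid approaches to quantization \cite{Haw}. In our examples, $C^*(G)$ is a field over the circle whose rational fibers live over a sphere with three cone points, and such a sphere carries no fibration of the required kind. Since Cartan subalgebras have no smoothness, we replace the Poisson bracket by the Bott index of almost commuting operators, which goes back to \cite{Voi, Lor, EL}. Proposition~\ref{prop:index}, which says that locally finite isotropy cannot carry this index, holds for general amenable groupoids and may be useful elsewhere. Arbitrary Cartan subalgebras of particular type~I algebras were studied earlier in \cite{LR, BR, KS}.

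Section~\ref{sec:prelim} fixes notation and introduces the groups. We prove the index obstruction in Section~\ref{sec:index}, and in Section~\ref{sec:spectrum} we describe the spectra that isotropy groups can contribute. Section~\ref{sec:fibers} shows that the groupoid models of a rational fiber are of only two kinds. These ingredients are combined in Section~\ref{sec:main}, and Section~\ref{sec:Z} contains the $\cZ$-stable example.

\section{Preliminaries on Cartan subalgebras and Nil groups}\label{sec:prelim}

\begin{defn}[{\cite[Definition 5.1]{Ren}}]
A \emph{Cartan subalgebra} of a $C^*$-algebra $B$ is a maximal Abelian subalgebra which contains an approximate identity for $B$, is the range of a faithful conditional expectation, and whose normalizers generate $B$.
\end{defn}

All groupoids below are second countable, locally compact Hausdorff and \'etale, unless they are introduced as subgroupoids. Each comes with a twist $\Sigma$, which we suppress: we write $C_c(\gpd)$ and $C^*(\gpd)$ for $C_c(\gpd,\Sigma)$ and $C^*_r(\gpd,\Sigma)$. The unit space is denoted $X$, the set of arrows with source $x$ is $\gpd x$, and the isotropy group at $x$ is $\gpd(x)$. Elements of $C^*(\gpd)$ are continuous sections of a line bundle over $\gpd$, and restriction to $X$ is a conditional expectation $\Phi$ onto $C_0(X)$. We write $\KK$ for the compact operators and $B^+$ for $B$ with a new unit adjoined.

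We will use the following standard facts.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} Every separable Cartan pair is of the form $(C^*(\gpd),C_0(X))$ with $\gpd$ topologically principal, and conversely \cite{Ren}. In that case every nonzero ideal meets $C_0(X)$ nontrivially \cite{Arm}. It therefore contains a nonzero ideal $C^*(\gpd|_U)$, with $U$ open and invariant, which again has a Cartan subalgebra.
\item\label{F2} If $C^*(\gpd)$ is nuclear, then $\gpd$ is amenable \cite{Tak}. For a closed invariant set $X'$, the algebra $C^*(\gpd|_{X'})$ is then the quotient of $C^*(\gpd)$ by the ideal generated by $C_0(X\setminus X')$.
\item\label{F3} For an open subgroupoid $\cH$, the closure of $C_c(\cH)$ in $C^*(\gpd)$ is $C^*(\cH)$. If $\gpd$ is amenable, it contains every element which vanishes off $\cH$. Indeed, the identity map is then a point-norm limit of multiplications by compactly supported positive definite functions (cf.~\cite{Tak}). For $U\subseteq X$ open, $C^*(\gpd|_U)$ is the hereditary subalgebra generated by $C_0(U)$.
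\item\label{F4} A densely defined lower semicontinuous trace on $C^*(\gpd)$ restricts to an invariant Radon measure on $X$. Conversely, each invariant Radon measure $\mu$ gives such a trace, namely $\mu\circ\Phi$.
\end{enumerate}

Suppose that $\gpd$ is amenable and that $p\colon X\to Z$ is a continuous map to a locally compact Hausdorff space which is constant on orbits. For $V\subseteq Z$ closed, we put $X_V=p\inv(V)$ and write $B_V=C^*(\gpd|_{X_V})$ for the corresponding quotient of $B=C^*(\gpd)$. Such a map $p$ arises whenever $B$ is a $C_0(Z)$-algebra and $C_0(Z)\,C_0(X)\subseteq C_0(X)$. This inclusion is automatic if $C_0(X)$ is maximal Abelian.

The next lemma is a special case of the Mackey machine.

\begin{lemma}\label{lem:mackey}
Let $C$ be a separable unital homogeneous $C^*$-algebra with spectrum $M$, and let $A$ be a twisted crossed product of $C$ by a finite group $H$. Assume that the set $M^\circ$ of points with trivial stabilizer is dense. There is a continuous surjection $\widehat A\to M/H$, which is a homeomorphism over $M^\circ/H$, such that:
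\begin{enumerate}[label=\textup{(\arabic*)}]
\item the fiber over the orbit of $m$ has at most $|H_m|$ points, with equality if the stabilizer $H_m$ is cyclic;
\item a sequence in $M^\circ/H$ which converges to the orbit of $m$ converges in $\widehat A$ to every point of that fiber.
\end{enumerate}
\end{lemma}

\begin{proof}
The map comes from the central subalgebra $C(M)^H$. By Clifford theory, the fiber over the orbit of $m$ is the spectrum of a twisted group algebra of $H_m$, which gives (1). Induction $m\mapsto\operatorname{Ind}m$ is continuous, $\operatorname{Ind}m$ is irreducible for $m\in M^\circ$, and $\operatorname{Ind}m$ contains every member of the fiber by Frobenius reciprocity. This gives the remaining assertions.
\end{proof}

\begin{defn}
A \emph{Nil group} is a group $G$ with an infinite cyclic normal subgroup $\langle z\rangle$ such that $G/\langle z\rangle$ is a wallpaper group, and such that the preimage $N$ of the translation lattice is non-Abelian and centralizes $z$. We call $G$ \emph{triangular} if $G/\langle z\rangle$ contains a rotation of order at least $3$.
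\end{defn}

\begin{example}\label{ex:groups}
The Heisenberg group $H_3(\ZZ)=\langle u,v\rangle$ has the Fourier automorphism $u\mapsto v$, $v\mapsto u\inv$, and $H_3(\ZZ)\rtimes\ZZ/4$ is a triangular Nil group. So is
\[
\langle a,b \mid a^3=b^3=(ab)^{-3}\rangle=\langle a,b,c,z\mid a^3=b^3=c^3=z,\ abc=1\rangle .
\]
This is the fundamental group of a Seifert manifold with base orbifold $S^2(3,3,3)$ and Euler number $\pm1$. That manifold has Nil geometry \cite{Sco}, so the group is torsion-free.
\end{example}

Let $G$ be a Nil group. Then $N$ is generated by $z$ and two elements $u,v$ with $[u,v]=z^\kappa$ for some $\kappa\geq1$. Since the commutator is an alternating form on $N/\langle z\rangle$, the centralizer $G_0$ of $z$ is the preimage of the orientation-preserving subgroup of $G/\langle z\rangle$. Thus $[G:G_0]\leq2$, and $F=G_0/N$ is a cyclic group of rotations. Its order $n$ is $3$, $4$ or $6$ exactly when $G$ is triangular.

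Put $\cN=C^*(N)$ and $\cR=C^*(G_0)$. These are algebras over $\TT=\RR/\ZZ$, and the fibers $\cN_\theta$ and $\cR_\theta$ are obtained by setting $z=e^{2\pi i\theta}$. The algebra $\cN_\theta$ is the rotation algebra of angle $\kappa\theta$, and we write $\tau_\theta$ for its canonical trace. Letting $\cR$ act on itself as a free right $\cN$-module, we get a $C(\TT)$-linear and fiberwise injective homomorphism
\[
 \iota\colon\cR\to M_n(\cN).
\]
Composing $\iota$ with a representation of $\cN$ gives the induced representation. As $\cN$ is a continuous field \cite{Ell}, so is $\cR$.

\begin{lemma}\label{lem:field}
Let $G$ be a triangular Nil group.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{it:irr} For irrational $\theta$, the algebras $\cN_\theta$ and $\cR_\theta$ are simple and infinite-dimensional, and each has a unique tracial state.
\item\label{it:K} Let $I$ be a nondegenerate compact interval with $\kappa I\cap\ZZ=\emptyset$. For each $\theta\in I$, evaluation $K_0(\cN_I)\to K_0(\cN_\theta)$ is an isomorphism. There is an isomorphism $K_0(\cN_I)\cong\ZZ^2$ under which $\tau_\theta$ takes the value $a+b\kappa\theta$ on $(a,b)$, for all $\theta\in I$.
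\item\label{it:rat} For rational $\theta$, Lemma~\ref{lem:mackey} applies to $\cN_\theta\subseteq\cR_\theta$, with $M$ a $2$-torus on which $F$ acts preserving orientation. The quotient $M/F$ is a $2$-sphere with three cone points, of orders $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{it:irr} is classical for $\cN_\theta$. Let $\tau$ be a tracial state on $\cR_\theta$ and let $g\in G_0\setminus N$. As $h$ runs through representatives of $N/\langle z\rangle$, the commutators $hgh\inv g\inv\in N$ are distinct modulo $\langle z\rangle$. Hence the conjugates $hgh\inv$ are orthonormal in $L^2(\tau)$. They all have the same trace, so $\tau(g)=0$ by Bessel's inequality. Thus $\tau$ is the canonical trace, which is faithful. Every nonzero quotient of $\cR_\theta$ has a tracial state because $G_0$ is amenable, so $\cR_\theta$ is simple.

For~\ref{it:K}, write $\cN_I=C(I\times\TT)\rtimes\ZZ$. Evaluation is an isomorphism by naturality of the Pimsner--Voiculescu sequence \cite{PV}. Rieffel's projection \cite{Rie}, whose trace is the fractional part of $\kappa\theta$, can be chosen continuously over $I$. Together with the unit, it forms a basis of $K_0(\cN_\theta)$ at irrational $\theta$, and hence a basis of $K_0(\cN_I)$.

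For~\ref{it:rat}, the algebra $\cN_\theta$ is homogeneous, with center generated by a sublattice $d\cdot(N/\langle z\rangle)$. Its spectrum $M$ is a torsor for the dual of this sublattice. A generator of $F$ acts by an affine map whose linear part is a rotation of order $n$. This map has a fixed point, so it is conjugate to its linear part, and the quotient is one of the three Euclidean orbifolds listed.
\end{proof}

\begin{rmk}\label{rmk:antiliminal}
For any locally compact Hausdorff space $Y$, neither $\cN$ nor $\cR\otimes C_0(Y)\otimes\KK$ has a nonzero commutative hereditary subalgebra. By continuity of the field, such a subalgebra would have nonzero image in a fiber with $\theta$ irrational, and those fibers are simple and non-elementary.
\end{rmk}

\section{The index of a bundle of locally finite groups}\label{sec:index}

In this section, $\gpd$ is an amenable twisted groupoid, $B=C^*(\gpd)$, and $p\colon X\to Z$ is a continuous map to a compact metrizable space which is constant on orbits. We fix $z_0\in Z$ and an open subgroupoid $\cH$ of $\gpd|_{X_{z_0}}$. We assume that $\cH$ is a \emph{bundle of locally finite groups}: its range and source maps agree, and each group $\cH(x)$ is locally finite. Let $e=\operatorname{diag}(1,0)\in M_2(\CC)$.

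\begin{prop}\label{prop:index}
Let $\beta\in e+M_2(C^*(\cH))$ be a projection with $\beta_{11}+\beta_{22}=1$. For every $\epsilon>0$, there are a closed neighborhood $V$ of $z_0$ and a projection $\tilde\beta\in e+M_2(C_c(\gpd|_{X_V}))$ such that $\|\tilde\beta_{z_0}-\beta\|<\epsilon$ and
\[
 \int\Tr\bigl(\Phi(\tilde\beta-e)\bigr)\,d\mu=0
\]
for every invariant Radon measure $\mu$ on $X_V$.
\end{prop}

Here $\Phi$ is applied entrywise and $\Tr$ adds the two diagonal entries. The proof rests on the fact that the multiplication table of a finite isotropy group survives in a neighborhood.

\begin{lemma}\label{lem:finite}
Let $K=K\inv\subseteq\gpd$ be compact, with $s(K)\subseteq K$ and $K\cap\gpd|_{X_{z_0}}\subseteq\cH$. There are $L\geq1$ and a closed neighborhood $V$ of $z_0$ such that the subgroupoid $\cK$ generated by $K\cap\gpd|_{X_V}$ is compact and satisfies $|\cK x|\leq L$ for all $x$.
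\end{lemma}

\begin{proof}
Fix $x_0\in s(K)\cap X_{z_0}$. The finite set $K\cap\gpd x_0$ generates a finite subgroup $\Gamma$ of $\cH(x_0)$. For $\gamma\in\Gamma$, choose a continuous section $w_\gamma\colon W\to\gpd$ of $s$ on a common neighborhood $W$ of $x_0$, with $w_\gamma(x_0)=\gamma$ and $w_1(x)=x$. Since $K$ is compact, we may shrink $W$ so that $K\cap s\inv(W)\subseteq\bigcup_\gamma w_\gamma(W)$. On a smaller neighborhood $W'$ of $x_0$ we have
\[
 r(w_\gamma(x))\in W\quad\text{and}\quad w_\eta\bigl(r(w_\gamma(x))\bigr)\,w_\gamma(x)=w_{\eta\gamma}(x)\qquad(\gamma,\eta\in\Gamma).
\]
By induction on length, every product of elements of $K$ with source $x\in W'$ is one of the $w_\gamma(x)$.

Finitely many such sets $W'$ cover $s(K)\cap X_{z_0}$. They also cover $s(K)\cap X_V$ for small $V$, which gives the bound $L$. Every element of $\cK$ is then a product of at most $L$ elements of $K$, so $\cK$ is compact.
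\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:index}]
We may assume $\epsilon<1$. Approximate $\beta-e$ within $\epsilon/8$ by a self-adjoint element of $M_2(C_c(\cH))$. Extend that element to a self-adjoint $h\in M_2(C_c(\gpd))$ whose support lies in the open set $\cH\cup(\gpd\setminus\gpd|_{X_{z_0}})$. This support is contained in a set $K$ as in Lemma~\ref{lem:finite}; let $L$, $V$ and $\cK$ be given by the lemma. Shrinking $V$ does not affect the bound $L$.

The fiber $B_{z_0}$ is the inductive limit of the algebras $B_V$. So for small $V$, the spectrum of $e+h$ in $M_2(B_V^+)$ omits $1/2$. Let $\tilde\beta$ be its spectral projection for $(1/2,\infty)$. Then $\tilde\beta_{z_0}\in e+M_2(C^*(\cH))$ and $\|\tilde\beta_{z_0}-\beta\|<\epsilon$. The element $\tilde\beta-e$ is a limit of linear combinations of words in $e$ and $h$ that contain $h$, so it is supported in $\cK$. Put
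\[
 \phi=\Tr\bigl(\Phi(\tilde\beta-e)\bigr)\in C_c(X_V).
\]

We claim that $\phi$ vanishes on $X_{z_0}$. This is clear outside the unit space of $\cH$. If $x$ is a unit of $\cH$, then $a\mapsto\Phi(a)(x)$ is a tracial state on $C^*(\cH)$, because $\cH$ is a bundle of groups. The projections $\tilde\beta_{z_0}$ and $\beta$ are unitarily equivalent over $C^*(\cH)^+$, so $\phi(x)=\Tr(\Phi(\beta-e))(x)=0$. Having proved the claim, we may shrink $V$ so that $|\phi|<1/L$.

Let $x$ be a unit of $\cK$. In the regular representation at $x$, the finite-dimensional space $\ell^2(\cK x)\otimes\CC^2$ is invariant under the projections $\tilde\beta$ and $e$. The difference of their ranks on this space is
\[
 \sum_{\gamma\in\cK x}\phi(r(\gamma)).
\]
This is an integer of absolute value less than $1$, so it is zero. Finally, $|\cK x|$ is constant along $\cK$-orbits and $\phi$ vanishes off $\cK^{(0)}$. Invariance of $\mu$ therefore gives
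\[
 \int\phi\,d\mu=\int_{\cK^{(0)}}\frac1{|\cK x|}\sum_{\gamma\in\cK x}\phi(r(\gamma))\,d\mu(x)=0.\qedhere
\]
\end{proof}

\section{The spectrum of a twisted virtually Abelian group}\label{sec:spectrum}

We next describe what an isotropy group can contribute to the spectrum of a subhomogeneous algebra. The \emph{rank} of a virtually Abelian group is the supremum of those $k$ for which it contains $\ZZ^k$. Rank zero means that the group is locally finite. The first assertion below is known in greater generality \cite{Hol}.

\begin{prop}\label{prop:blocks}
Let $\Gamma$ be a countable group with a $2$-cocycle $\sigma$ such that $C^*_r(\Gamma,\sigma)$ is subhomogeneous. Then $\Gamma$ is virtually Abelian. If its rank $k$ is not zero, the spectrum of $C^*_r(\Gamma,\sigma)$ is partitioned into closed sets, called \emph{blocks}, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
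\item\label{it:block} Each block is the spectrum of an algebra as in Lemma~\ref{lem:mackey}. The orbit space and stabilizers are those of a finite group $H$ acting on a compact connected Abelian group $T$ of dimension $k$, by affine maps with distinct linear parts.
\item\label{it:c} There is a continuous map $c$ from the spectrum to a compact Hausdorff space such that the preimage of each connected component is a finite union of blocks.
\end{enumerate}
\end{prop}

\begin{proof}
By Fell's absorption principle, $C_r^*(\Gamma)$ embeds in the subhomogeneous algebra $C^*_r(\Gamma,\sigma)\otimes C^*_r(\Gamma,\bar\sigma)$. By Thoma's theorem \cite{Tho}, $\Gamma$ has an Abelian subgroup of finite index. On it, consider the bicharacter $\sigma(a,a')\overline{\sigma(a',a)}$. In a finite-dimensional $\sigma$-representation, elements from distinct cosets of its radical are eigenvectors for conjugation with distinct characters. They are linearly independent, so the radical has finite index. Its normal core $\cA$ is an Abelian normal subgroup of finite index in $\Gamma$ on which $\sigma$ is symmetric.

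The spectrum $\mathfrak B$ of $C^*(\cA,\sigma)$ is the space of one-dimensional $\sigma$-representations of $\cA$ \cite[Section 3]{DGN}, which is a torsor for $\widehat\cA$. Restriction of representations defines a continuous finite-to-one map $c$ from the spectrum of $C^*_r(\Gamma,\sigma)$ to $\mathfrak B/\Gamma$.

Let $\cA_t$ be the torsion subgroup of $\cA$, and let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $\cA/\cA_t$. The group $\Gamma_0/\cA_t$ is central-by-finite, so its commutator subgroup is finite by Schur's theorem. Hence the torsion elements of $\Gamma_0$ form a subgroup. The quotient $\Lambda$ is torsion-free Abelian and contains $\cA/\cA_t$ with finite index, and $\Gamma/\Gamma_0$ acts faithfully on it.

Fix an irreducible $\sigma$-representation $\rho$ of $\Gamma_0$, of dimension $d$, and twist it by the characters $t\in\widehat\Lambda$. If $\rho\otimes t\cong\rho$, then $t|_\cA$ is a ratio of two constituents of $\rho|_\cA$, so the stabilizer of $\rho$ is finite. Let $T$ be the quotient of $\widehat\Lambda$ by this stabilizer. The irreducible representations of the image of
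\[
 C^*(\Gamma_0,\sigma)\to C(\widehat\Lambda,M_d),\qquad a\mapsto\bigl(t\mapsto(\rho\otimes t)(a)\bigr),
\]
are exactly the $\rho\otimes t$. Thus the orbit $\widehat\Lambda\rho$ is closed and is the spectrum of a homogeneous algebra. In particular it is Hausdorff, and hence homeomorphic to $T$.

Let $M$ be the union of the finitely many $\Gamma$-conjugates of $\widehat\Lambda\rho$. Define the block of $\rho$ to consist of the irreducible $\sigma$-representations of $\Gamma$ whose restriction to $\Gamma_0$ has its constituents in $M$. The blocks are closed and partition the spectrum. The block of $\rho$ is the spectrum of a twisted crossed product by $\Gamma/\Gamma_0$ of the homogeneous algebra with spectrum $M$.

Let $H\leq\Gamma/\Gamma_0$ be the stabilizer of $\widehat\Lambda\rho\cong T$. It acts on $T$ by affine maps. The linear parts are distinct, because $\widehat T$ has finite index in the torsion-free group $\Lambda$. The fixed set of a nontrivial element of $H$ is therefore empty or a coset of a proper closed subgroup, and so is nowhere dense. This proves~\ref{it:block}.

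Restriction maps $\widehat\Lambda$ onto the identity component of $\widehat\cA$. Hence $c$ maps each block onto a component of $\mathfrak B/\Gamma$. Since $c$ is finite-to-one, \ref{it:c} follows.
\end{proof}

\section{Computing the rational fibers}\label{sec:fibers}

Throughout this section we assume that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ is a triangular Nil group and $\theta$ is rational;
\item $\gpd$ is a twisted groupoid, not necessarily topologically principal; and
\item $B=C^*(\gpd)$ is a full hereditary subalgebra of $\cR_\theta\otimes\KK$.
\end{enumerate}

\begin{thm}\label{thm:dichotomy}
Either $X$ is a single discrete orbit, or all isotropy groups of $\gpd$ are locally finite.
\end{thm}

The rest of the section proves this theorem. Let $S=M/F$ be the sphere of Lemma~\ref{lem:field}\ref{it:rat}, and let $S^\circ$ be the complement of the cone points. The spectrum $P$ of $B$ is that of $\cR_\theta$, so it is quasi-compact. Lemma~\ref{lem:mackey} gives a map $q\colon P\to S$, and the number of points over a cone point is its order. We regard $S^\circ$ as a dense open subset of $P$ and write $\pi_w$ for the representation at $w\in S^\circ$. These representations are induced from $\cN_\theta$, so $w\mapsto\norm{\pi_w(a)}$ is continuous on $S^\circ$ for each $a\in B$.

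We begin with a uniform version of the fact that CCR groupoids have closed orbits (cf.~\cite{Cla}).

\begin{lemma}\label{lem:orbits}
For each compact $K\subseteq X$, the number $|K\cap O|$ is bounded over all orbits $O$. In particular, orbits are closed and discrete. The spectra $P_O$ of the quotients $C^*(\gpd|_O)$ partition $P$ into closed sets. For $x\in O$, the twisted group algebra of $\gpd(x)$ is subhomogeneous with spectrum $P_O$.
\end{lemma}

\begin{proof}
Choose $f,f'\in C_c(X)$ with $f=1$ near $K$ and $f'f=f$. Choose $a\in M_d(\cR_\theta)$ with $\norm{a-f'}<1$. For any irreducible representation $\pi$ of $\cR_\theta\otimes\KK$, the operator $\pi(a)$ is injective on the range of $\pi(f)$. So the rank of $\pi(f)$ is bounded independently of $\pi$.

Let $x_1,\dots,x_m\in K\cap O$ be distinct. Using small bisections from $x_1$ to $x_i$, we find $a_i\in C_c(\gpd)$ such that $a_i^*a_i$ is a fixed nonzero function and the functions $a_ia_i^*$ have disjoint supports inside $\{f=1\}$. If $\pi(a_1^*a_1)\neq0$, then $\pi(f)$ has rank at least $m$. This bounds $m$.

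An irreducible representation of $B$ maps $C_0(X)$ nondegenerately into the compact operators. Hence some $x\in X$ has a nonzero eigenspace. The closed span of the eigenspaces over the orbit $O$ of $x$ is invariant, so the representation factors through $C^*(\gpd|_O)$ by~\ref{F2}. The orbit $O$ is unique. Finally, the twisted group algebra of $\gpd(x)$ is the full corner of $C^*(\gpd|_O)$ given by the projection $1_{\{x\}}$, and this projection has bounded rank by the first paragraph.
\end{proof}

By Proposition~\ref{prop:blocks}, the isotropy groups are virtually Abelian. Let $\rk O$ be the rank of the isotropy along $O$. For $w\in S^\circ$, let $O_w$ be the orbit with $\pi_w\in P_{O_w}$. Then
\begin{equation}\label{eq:norm}
 \norm{\pi_w(f)}=\max_{x\in O_w}|f(x)|\qquad\text{for }f\in C_c(X).
\end{equation}

Let $S_O$ be the closure of $P_O\cap S^\circ$ in $S$. If $S_O$ contains a cone point, then $P_O$ contains the whole fiber over it, by Lemma~\ref{lem:mackey}(2). The compact sets $S_O$ are therefore pairwise disjoint, and they cover $S^\circ$.

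\begin{defn}
A \emph{leaf} is a connected component of some $S_O$, or a singleton consisting of a cone point which lies in no $S_O$.
\end{defn}

The leaves partition $S$ into continua. Their shapes are governed by the rank.

\begin{lemma}\label{lem:leaves}
Let $\ell$ be a component of $S_O$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\rk O=0$, then $\ell$ is a point.
\item If $\rk O=1$, then either $\ell$ is a Jordan curve in $S^\circ$, or $\ell$ has empty interior, does not separate $S$, and contains exactly one cone point, which has order $2$.
\item If $\rk O\geq2$, then $\ell$ has nonempty interior.
\end{enumerate}
Moreover, every orbit of nonzero rank is of the form $O_w$ with $w\in S^\circ$.
\end{lemma}

\begin{proof}
If $\rk O=0$, then $P_O$ is the spectrum of an AF algebra, so it has a basis of quasi-compact open sets. Its open Hausdorff subset $P_O\cap S^\circ$ is thus zero-dimensional. As $S_O$ differs from this set by finitely many points, (1) follows.

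Suppose $k=\rk O\geq1$. Let $Q\subseteq P_O$ be a block, with its map $Q\to T/H$. The points of one fiber of this map are limits of a common sequence, so $q$ is constant on the fiber. A continuous surjection from a quasi-compact space to a Hausdorff space is a quotient map. Hence $q(Q)$ is a continuous image of $T/H$. It is infinite because $q$ is finite-to-one, so it is a nondegenerate continuum. In particular $q(Q)\cap S^\circ$ is dense in $q(Q)$, which proves the last assertion of the lemma.

By Lemma~\ref{lem:mackey}(2), it follows that $Q=q\inv(q(Q))$ and that each fiber of $q$ in $Q$ consists of limits of a common sequence in $Q$. So the maps $Q\to T/H$ and $Q\to q(Q)$ have the same fibers, and $q(Q)\cong T/H$. For the same reason, the map $c$ of Proposition~\ref{prop:blocks}\ref{it:c} descends to $q(P_O)=S_O$. The leaf $\ell$ is therefore covered by finitely many of the disjoint continua $q(Q)$, and so it equals one of them. We conclude that $\ell\cong T/H$.

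If $k\geq2$, every nonempty open subset of $T$ contains an embedded $2$-disc, as one sees from the map $\operatorname{Hom}(\widehat T,\RR)\to T$. Near a point with trivial stabilizer, such a disc embeds in $\ell$. Invariance of domain gives (3).

If $k=1$, then $\widehat T$ is a subgroup of $\QQ$, so the linear parts of elements of $H$ are $\pm1$. Comparing the sizes of fibers, we see that the cone points on $\ell$ correspond to the points of $T$ with nontrivial stabilizer, and that they all have order $2$.

Suppose that $H$ is trivial. Then $\ell\cong T$ lies in $S^\circ$. By Alexander duality, $\widehat T\cong\check H^1(\ell;\ZZ)$ is free Abelian, so $T$ is a circle.

Suppose instead that $H$ is generated by a map $t\mapsto t_0-t$. This map has a fixed point because $T$ is divisible. As $S$ has at most one cone point of order $2$, the leaf contains exactly one cone point. We have $\check H^1(\ell;\QQ)=\check H^1(T;\QQ)^H=0$ by \cite[Chapter III]{Bre}, so $\ell$ does not separate $S$. Its interior is empty, since a dense open subset of $\ell$ is locally homeomorphic to the one-dimensional space $T$.
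\end{proof}

The next lemma controls how leaves vary. It is here that we use most strongly that $\gpd$ is \'etale and Hausdorff.

\begin{lemma}\label{lem:semicts}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{it:usc} If a sequence of leaves converges in the Hausdorff metric, its limit is contained in a leaf.
\item\label{it:lsc} For each integer $k\geq1$, the set $\Omega_k=\{w\in S^\circ:\rk O_w\geq k\}$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{it:usc}, let $\ell_i\to C$. We may assume that the continuum $C$ is not a point and that $\ell_i\subseteq S_{O_i}$. As $P$ is quasi-compact, some relatively compact open set $U\subseteq X$ meets every orbit. Let $L$ bound $|U\cap O|$ over all orbits $O$.

Each $w\in C\cap S^\circ$ is a limit of points $w_i\in\ell_i$. By~\eqref{eq:norm}, every neighborhood of a point of $O_w$ then meets $O_i$ for all large $i$. At most $L$ points of $U$ have this property, so at most $L$ orbits occur as $O_w$ with $w\in C\cap S^\circ$. Since $C\cap S^\circ$ is dense in $C$, the continuum $C$ lies in a finite union of the disjoint compact sets $S_O$. Hence it lies in one leaf.

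For~\ref{it:lsc}, let $w\in\Omega_k$ and $x\in O_w$, and let $\gamma_1,\dots,\gamma_k$ be a basis of a copy of $\ZZ^k$ in $\gpd(x)$. Let $L$ bound the number of points that an orbit can have in a fixed compact neighborhood of $x$. A bisection through $\gamma_j$ defines a partial homeomorphism fixing $x$, under which all points sufficiently near $x$ have period at most $L$. After replacing each $\gamma_j$ by $\gamma_j^{L!}$, we may therefore extend the $\gamma_j$ to continuous sections $y\mapsto\gamma_j(y)\in\gpd(y)$ over an open neighborhood $U$ of $x$. Since $X$ is open in $\gpd$, we may shrink $U$ so that these sections commute. We may also assume $U\cap O_w=\{x\}$.

We obtain homomorphisms $\ZZ^k\to\gpd(y)$ for $y\in U$. For $\nu\in\ZZ^k\setminus\{0\}$, let $U_\nu$ be the set of $y\in U$ at which $\nu$ is in the kernel. It is clopen in $U$, because $X$ is clopen in $\gpd$, and it omits $x$.

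Choose $f\in C_c(U)$ with $0\leq f\leq1$ and $f(x)=1$. By~\eqref{eq:norm}, there is a connected neighborhood $\Delta\subseteq S^\circ$ of $w$ such that $\norm{\pi_{w'}(f-f^2)}<3/16$ and $\norm{\pi_{w'}(f)}>3/4$ for all $w'\in\Delta$. The first inequality says that $f$ takes no value in $[1/4,3/4]$ on $O_{w'}$. For each $\nu\neq0$, the continuous function $w'\mapsto\norm{\pi_{w'}(f1_{U_\nu})}$ thus avoids $[1/4,3/4]$ on $\Delta$. It vanishes at $w$, so it stays below $1/4$.

Given $w'\in\Delta$, pick $y\in O_{w'}$ with $f(y)>3/4$. Then $y$ lies in no $U_\nu$, so $\ZZ^k$ embeds in $\gpd(y)$.
\end{proof}

The last ingredient is plane topology, in the spirit of the Poincar\'e--Bendixson theorem.

\begin{lemma}\label{lem:plane}
Suppose that a $2$-sphere $S$ is partitioned into continua, called leaves, which satisfy Lemma~\ref{lem:semicts}\ref{it:usc}. Assume that each leaf is either a Jordan curve or is \emph{singular}, meaning that it has empty interior and does not separate $S$. If the union of the Jordan curve leaves is open and nonempty, then there are at most two singular leaves.
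\end{lemma}

\begin{proof}
By a \emph{disc} we mean the closure of one side of a Jordan curve leaf. A disc is a union of leaves.

We first show that every disc contains a singular leaf. If not, take a maximal chain of discs inside it. The intersection of the chain contains a leaf, and this leaf bounds a disc $\Delta$ contained in every member of the chain. A leaf in the interior of $\Delta$ bounds a strictly smaller disc, contradicting maximality.

Now suppose that there are three singular leaves, and mark a point on each. Some disc contains at least two marked points. Take a maximal chain of such discs and let $K$ be its intersection, so that $K$ contains at least two marked points. There is a decreasing sequence $\Delta_i$ in the chain with intersection $K$. After passing to a subsequence, the curves $\partial\Delta_i$ converge to a subset of a leaf $\ell$. Every connected neighborhood of a point of $\partial K$ meets $\partial\Delta_i$ for large $i$, so $\partial K\subseteq\ell$.

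Each component of $S\setminus\ell$ is thus contained in $K$ or disjoint from $K$. The first case occurs, because $\ell$ contains at most one marked point. The second occurs, because $S\setminus K$ is open and nonempty while $\ell$ has empty interior. So $\ell$ separates $S$. It follows that $\ell$ is a Jordan curve and $K$ is a disc bounded by it.

By the Schoenflies theorem, $\ell$ has an annular neighborhood $A$ which meets no singular leaf. Let $\ell'$ be the leaf through an interior point of $K$. If this point is close enough to $\ell$, then $\ell'\subseteq A$ by our hypothesis on limits of leaves. By the first step, $\ell'$ does not bound a disc in $A$. Hence the region between $\ell$ and $\ell'$ lies in $A$ and contains no marked point. So $\ell'$ bounds a disc, strictly smaller than $K$, with the same marked points. This contradicts maximality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
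Suppose that some orbit has rank at least $2$. By Lemmata~\ref{lem:leaves} and~\ref{lem:semicts}, the set $\Omega_2$ is open and nonempty, and each leaf which meets it has nonempty interior. There are only countably many such leaves. By Sierpi\'nski's theorem, a continuum cannot be partitioned into countably many nonempty closed sets unless there is just one. So each closed round disc in $\Omega_2$ lies in a single leaf. If $\ell\subseteq S_O$ is a leaf meeting $\Omega_2$, then $\ell\cap S^\circ$ is therefore open and closed in the connected space $S^\circ$. Thus $P_O\supseteq S^\circ$, whence $P_O=P$ and $X=O$.

Suppose next that all ranks are at most $1$ and that some orbit has rank $1$. By Lemma~\ref{lem:leaves}, every leaf is a Jordan curve or is singular, and at most one singular leaf is not a point. The union of the Jordan curve leaves is obtained from the nonempty open set $\Omega_1$ by removing at most this one nowhere dense leaf. So it is open and nonempty. But the three cone points lie on three distinct singular leaves, contradicting Lemma~\ref{lem:plane}.

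In the remaining case all ranks are zero, so all isotropy groups are locally finite.
\end{proof}

\begin{rmk}
For $F=\ZZ/2$, the sphere has four cone points of order $2$. It is then fibered by circles, with two singular leaves that are arcs joining the cone points in pairs. This is the fibration produced by a dynamical Cartan subalgebra.
\end{rmk}

\section{Groups without Cartan subalgebras}\label{sec:main}

We can now state our first main result.

\begin{thm}\label{thm:main}
Let $G$ be a virtually polycyclic group of Hirsch length at most three with no nontrivial finite normal subgroup. The following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{m1} $C^*(G)$ has a Cartan subalgebra.
\item\label{m2} For some separable type~I $C^*$-algebra $C$, some nonzero hereditary subalgebra of $C^*(G)\otimes C$ has a Cartan subalgebra.
\item\label{m3} $G$ is not a triangular Nil group.
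\item\label{m4} $G$ has an Abelian normal subgroup $\cS$ such that $C^*(\cS)$ is a Cartan subalgebra of $C^*(G)$.
\end{enumerate}
\end{thm}

Wallpaper groups have no nontrivial finite normal subgroups, so every Nil group satisfies the hypotheses. Taking $C=C(\TT^m)\otimes\KK$, we obtain the following.

\begin{cor}
Let $G$ be a triangular Nil group, such as one of those in Example~\ref{ex:groups}, and let $m\geq0$. No separable $C^*$-algebra which is Morita equivalent to a nonzero ideal of $C^*(G\times\ZZ^m)$ has a Cartan subalgebra.
\end{cor}

The main implication is \ref{m2}$\implies$\ref{m3}. We deduce it from a statement about groupoids which need not be topologically principal. Until the end of the proof of Proposition~\ref{prop:rigid}, we assume that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ is a triangular Nil group, and $Y$ is a second countable locally compact Hausdorff space;
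\item $B=C^*(\gpd)$ is a nonzero hereditary subalgebra of $\cR\otimes C_0(Y)\otimes\KK$; and
\item $C_0(X)$ is invariant under the central multipliers $C_0(\TT\times Y)$.
\end{enumerate}

\begin{prop}\label{prop:rigid}
There is a nonempty open set $U\subseteq X$ such that $C^*(\gpd|_U)$ commutes with $C_0(X)$.
\end{prop}

Assumption (c) gives a map $p\colon X\to\TT\times Y$. We call $(\theta,y)$ rational if $\theta$ is. A \emph{box} is a nonempty set $J\times W$, with $W\subseteq Y$ open and $J$ an open interval such that $\kappa J\cap\ZZ=\emptyset$. The map $\iota$ embeds each fiber $B_{\theta,y}$ in $\cN_\theta\otimes\KK$, and we write $\tr_{\theta,y}$ for the restriction of $\tau_\theta\otimes\Tr$ to it.

\begin{lemma}\label{lem:transitive}
There is a box such that $X_{\theta,y}$ is a single discrete orbit for each of its rational points $(\theta,y)$.
\end{lemma}

\begin{proof}
By continuity of the field, $B$ has a nonzero fiber at some point with $\theta$ irrational. There $\cR_\theta$ is simple and unital. So the ideal of $\cR\otimes C_0(Y)$ determined by $B$ contains an element which is invertible in all nearby fibers. Thus $B_{\theta,y}$ is full in $\cR_\theta\otimes\KK$ throughout some box $J\times W$.

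Fix a rational point $(\theta_0,y)$ of this box and a compact interval $I\subseteq J$ with $\theta_0$ in its interior. We restrict everything to $I\times\{y\}$ and drop $y$ from the notation. By Theorem~\ref{thm:dichotomy}, it suffices to rule out that all isotropy groups over $X_{\theta_0}$ are locally finite. Suppose that they are.

We first find a bundle of groups. Choose a nonempty relatively compact open set $U_0\subseteq X_{\theta_0}$, and an orbit meeting it in the largest possible number of points $x_1,\dots,x_m$. Bisections from $x_1$ to the $x_i$ carry a small open neighborhood $U_1$ of $x_1$ to $m$ disjoint subsets of $U_0$. By maximality of $m$, no orbit meets $U_1$ twice. So $\cH=\gpd|_{U_1}$ is a bundle of locally finite groups.

Next we place a Bott projection over $\cH$. Choose $f\in C_c(U_1)$ with $0\leq f\leq1$ and $f=1$ on a nonempty open set $U_2$. By~\eqref{eq:norm} and the density of $S^\circ$ in the spectrum, there is an open disc $\Delta\subseteq S^\circ$ such that $O_w$ meets $U_2$ for all $w\in\Delta$. For these $w$, the operator $\pi_w(f)$ is a nonzero projection. The functions in $C_0(\Delta)$ are central multipliers of $B_{\theta_0}$, so
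\[
 \psi\colon C_0(\Delta)\to C^*(\cH),\qquad \psi(g)=gf,
\]
is a $*$-homomorphism. Let $\beta$ be the image under $\psi$ of the Bott projection in $e+M_2(C_0(\Delta))$. The Bott projection has rank one, so $\beta_{11}+\beta_{22}=1$.

Apply Proposition~\ref{prop:index} with $\epsilon=1$. We get a projection $\tilde\beta$ over a compact interval $V$ around $\theta_0$, and a class
\[
 \xi=\iota_*\bigl([\tilde\beta]-[e]\bigr)\in K_0(\cN_V).
\]
We claim that $\xi\neq0$. Since $H^3(M;\ZZ)=0$, we have $\cN_{\theta_0}\otimes\KK\cong C(M,\KK)$. The preimage of $\Delta$ in $M$ consists of $n$ discs, and $\iota(f)$ is a projection of constant positive rank on each. As $F$ preserves orientation, all these discs map to $\Delta$ with the same orientation. The first Chern number of $\xi_{\theta_0}\in K^0(M)$ is therefore, up to sign, the sum of these ranks. This proves the claim.

Let $\theta\in V$ be irrational. By Lemma~\ref{lem:field}\ref{it:K}, we have $\tau_\theta(\xi)\neq0$. On the other hand, $\tr_\theta$ restricts to a nonzero invariant Radon measure $\mu$ on $X_\theta$. By Lemma~\ref{lem:field}\ref{it:irr}, the algebra $B_\theta$ has only one densely defined lower semicontinuous trace up to scaling, so $\tr_\theta=\mu\circ\Phi$ by~\ref{F4}. The entries of $\tilde\beta-e$ have compact support, and so lie in a hereditary subalgebra on which $\tr_\theta$ is bounded. Hence
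\[
 \tau_\theta(\xi)=(\tr_\theta\otimes\Tr)(\tilde\beta_\theta-e)=\int\Tr\bigl(\Phi(\tilde\beta-e)\bigr)\,d\mu=0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
We work inside the box of Lemma~\ref{lem:transitive}. Pick a point of a rational fiber, and a compact neighborhood $K$ of it in $X$ which contains no other point of that fiber. The compact set $p(\partial K)$ omits the corresponding parameter. After shrinking the box around this parameter, we may therefore assume that the part of $K$ over the box is open. Its characteristic function defines projections $1_K(\theta,y)\in B_{\theta,y}$, whose norms and traces depend continuously on $(\theta,y)$.

For fixed $y$, Lemma~\ref{lem:field}\ref{it:K} gives integers $a,b$ such that
\[
 \tr_{\theta,y}\bigl(1_K(\theta,y)\bigr)=a+b\kappa\theta .
\]
These integers depend continuously on $y$. Shrinking the box again, we may assume that $(a,b)$ is constant and nonzero.

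Let $(\theta_1,y_1)$ be a rational point of the box, and write $K\cap X_{\theta_1,y_1}=\{x_1,\dots,x_d\}$. Over a smaller box around $(\theta_1,y_1)$, the set $K$ splits into relatively clopen pieces $K_1,\dots,K_d$ with $x_i\in K_i$. The points $x_i$ lie in one orbit, so the projections $1_{K_i}(\theta_1,y_1)$ are mutually equivalent. By Lemma~\ref{lem:field}\ref{it:K}, applied to a small interval around $\theta_1$, the number $d$ divides both $a$ and $b$.

We may thus choose $(\theta_1,y_1)$ so that $d$ is as large as possible. On a small box around it, all the projections $1_{K_i}(\theta,y)$ are nonzero. By maximality of $d$, the set $K_1$ meets each rational fiber over this box in exactly one point. Let $U$ be the part of $K_1$ over this box, which is open. For $f\in C_0(X)$ and $h\in C^*(\gpd|_U)$, the commutator $[f,h]$ vanishes in every rational fiber. The rational points are dense and the field is continuous, so $[f,h]=0$.
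\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications \ref{m4}$\implies$\ref{m1}$\implies$\ref{m2} are trivial.

For \ref{m2}$\implies$\ref{m3}, suppose that $G$ is a triangular Nil group and that a nonzero hereditary subalgebra $B$ of $C^*(G)\otimes C$ has a Cartan subalgebra. If $G=G_0$, put $\mathcal I=\cR$. Otherwise, let $\mathcal I$ be the ideal of $C^*(G)$ generated by the functions of $z$ that vanish at $\pm1$. It is essential, since $z$ has no eigenvectors in the regular representation. It is isomorphic to $M_2$ over an ideal of $\cR$, since $G/G_0$ interchanges the two open half-circles.

The algebra $C$ has an essential ideal with continuous trace \cite[Theorem 6.2.11]{Ped}. That ideal is generated by ideals $C_1$ with $C_1\otimes\KK\cong C_0(Y)\otimes\KK$. The tensor product of essential ideals is essential, so $B\cap(\mathcal I\otimes C_1)\neq0$ for some such $C_1$. By~\ref{F1}, we may replace $B$ by a nonzero ideal contained in this intersection. Then $B$ is isomorphic to a hereditary subalgebra of $\cR\otimes C_0(Y)\otimes\KK$, and its Weyl groupoid satisfies (a)--(c). As $C_0(X)$ is maximal Abelian, Proposition~\ref{prop:rigid} yields a nonzero commutative hereditary subalgebra $C^*(\gpd|_U)$. This contradicts Remark~\ref{rmk:antiliminal}.

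For \ref{m3}$\implies$\ref{m4}, it suffices to find an Abelian normal subgroup $\cS$ which is its own centralizer. Such a subgroup is free Abelian, so $G/\cS$ acts faithfully by automorphisms, and hence topologically freely, on the torus $\widehat\cS$. Then $C^*(G)$ is a twisted crossed product $C(\widehat\cS)\rtimes G/\cS$ in which $C^*(\cS)$ is Cartan; this is the situation of \cite{DGNRW, IKRSW, DGN}.

We will use twice that a normal subgroup of $G$ whose center has finite index is Abelian. Indeed, its commutator subgroup is finite by Schur's theorem, and is normal in $G$.

Let $N$ be the Fitting subgroup of $G$, which is torsion-free. In a polycyclic group the Fitting subgroup contains its centralizer. Applying this to the solvable radical of $G$, we see that $Z(N)$ has finite index in $C_G(N)$. Hence $C_G(N)$ is Abelian and lies in $N$. If $N$ is Abelian, we take $\cS=N$.

Otherwise $N$ has Hirsch length three and finite index, with center $\langle z\rangle\cong\ZZ$ and $N/\langle z\rangle\cong\ZZ^2$. Let $N'$ be the kernel of the action of $G$ on $N/\langle z\rangle$. It centralizes $z$, and $N'/\langle z\rangle$ is central-by-finite. The commutator subgroup of $N'/\langle z\rangle$ is thus finite. Its preimage in $G$ is normal and central-by-finite, so it is Abelian and lies in $N$. As $N/\langle z\rangle$ is torsion-free, this commutator subgroup is trivial. Hence $N'$ is nilpotent, and $N'=N$. It follows that $G/\langle z\rangle$ is a wallpaper group with lattice $N/\langle z\rangle$, so $G$ is a Nil group.

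By~\ref{m3}, the point group has no rotations other than $\pm1$. It therefore preserves a rational line. Let $\cS\subseteq N$ be the preimage of the lattice points on this line, which is an Abelian normal subgroup. An element centralizing $\cS$ preserves orientation and fixes the line pointwise, so it lies in $N$. It then lies in $\cS$, because the commutator form on $N/\langle z\rangle$ is nondegenerate.
\end{proof}

Invariant Cartan subalgebras for finite group actions play a central role in the work of Barlak and Li on the UCT \cite{BL}. Proposition~\ref{prop:rigid} shows that a very familiar action has none.

\begin{cor}
No Cartan subalgebra of $C^*(H_3(\ZZ))$ is invariant under the Fourier automorphism.
\end{cor}

\begin{proof}
Suppose that $C_0(X)$ is an invariant Cartan subalgebra. Then $\ZZ/4$ acts on its Weyl groupoid and twist. The algebra $C^*(H_3(\ZZ)\rtimes\ZZ/4)$ is the twisted algebra of the semidirect product groupoid, which has the same unit space $X$. Since $C_0(X)$ contains the center of $C^*(H_3(\ZZ))$, Proposition~\ref{prop:rigid} applies. The hereditary subalgebra of $C^*(H_3(\ZZ))$ generated by $C_0(U)$ then commutes with $C_0(X)$, so it is commutative. This contradicts Remark~\ref{rmk:antiliminal}.
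\end{proof}

\section{A \texorpdfstring{$\cZ$}{Z}-stable algebra without Cartan subalgebras}\label{sec:Z}

In Section~\ref{sec:fibers}, infinite isotropy produced circles and tori in the spectrum. We now deform a space which contains no arcs at all. The resulting obstruction survives tensoring with the Jiang--Su algebra $\cZ$.

\begin{thm}\label{thm:Z}
There is a separable unital type~I $C^*$-algebra $\cE$ such that $\cE\otimes C$ has no Cartan subalgebra, for every separable unital nuclear $C^*$-algebra $C$ with a tracial state. The algebra $\cE\otimes\cZ$ has finite nuclear dimension, and all of its subquotients satisfy the UCT.
\end{thm}

The following lemma takes the place of Theorem~\ref{thm:dichotomy}.

\begin{lemma}\label{lem:center}
Let $\gpd$ be an amenable twisted groupoid with compact unit space, and let $C(\Omega)$ be a unital central subalgebra of $C^*(\gpd)$. If every path in $\Omega$ is constant, then $C(\Omega)\subseteq C^*(\cH)$ for an open bundle $\cH\subseteq\gpd$ of locally finite groups.
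\end{lemma}

\begin{proof}
Central elements commute with $C(X)$, so they vanish off the isotropy. Let $\cH$ be the open subgroupoid generated by the open supports of the elements of $C(\Omega)$. It is a bundle of groups, and $C(\Omega)\subseteq C^*(\cH)$ by~\ref{F3}.

Fix $x\in X$, put $\Gamma=\gpd(x)$, and let $\sigma$ be a cocycle for the twist on $\Gamma$. Compressing the regular representation at $x$ to $\ell^2(\Gamma)$ restricts sections to $\Gamma$. Elements of $C(\Omega)$ leave $\ell^2(\Gamma)$ invariant, so we obtain a unital $*$-homomorphism $\rho$ from $C(\Omega)$ to the center of $C^*_r(\Gamma,\sigma)$. The coefficients of a central element are square-summable, and their moduli are invariant under conjugation. So $\rho$ takes values in the center of $C^*_r(\Gamma_f,\sigma)$, where $\Gamma_f$ is the subgroup of elements with finite conjugacy class.

Each homomorphism $\chi\colon\Gamma_f\to\RR$ defines a flow $\alpha_t(\gamma)=e^{it\chi(\gamma)}\gamma$ on $C^*_r(\Gamma_f,\sigma)$. For any character $\omega$ of the center, $t\mapsto\omega\circ\alpha_t\circ\rho$ is a path in $\Omega$, and hence is constant. Thus the range of $\rho$ is fixed by $\alpha$, which means that $\cH(x)\subseteq\ker\chi$.

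By \cite{Neu}, the torsion elements of $\Gamma_f$ form a locally finite subgroup with torsion-free Abelian quotient. This subgroup is the intersection of the kernels of all such $\chi$, so it contains $\cH(x)$.
\end{proof}

We recall the Bott index from \cite{Lor, EL}. To unitaries $u,v$ one associates, by a fixed formula, a self-adjoint $2\times2$ matrix $\beta(u,v)$ whose diagonal entries add up to $1$. It is a projection if $u$ and $v$ commute, and is close to one if they almost commute. For almost commuting $u,v\in M_m$, the \emph{Bott index} is the rank of this nearby projection minus $m$. It is invariant under homotopies of almost commuting pairs. For the clock and shift matrices of \cite{Voi} and large $m$, it equals $\pm1$.

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Bing's pseudo-circle \cite{Bin} is a plane continuum $\Psi$ which separates the plane and contains no arc. Place it so that it separates $0$ from $\infty$. For each $j\geq1$, choose a loop $\lambda_j\colon\TT\to\CC\setminus\{0\}$ of winding number one that lies within $1/j$ of $\Psi$. Choose also a homotopy $\lambda_j^t\colon\TT\to\TT$ from $\lambda_j/|\lambda_j|$ to the identity, where $\TT$ is now the unit circle.

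Let $u_j,v_j\in M_{m_j}$ be the clock and shift matrices, and put $a_j=\lambda_j(u_j)$ and $b_j=\lambda_j(v_j)$. We take $m_j$ so large that the commutators
\[
 [a_j,b_j],\qquad[a_j^*,b_j],\qquad[\lambda_j^t(u_j),\lambda_j^t(v_j)]\quad(0\leq t\leq1)
\]
have norm less than $1/j$. For large $j$, the unitary parts of $a_j$ and $b_j$ then have Bott index $\pm1$.

Let $\cE\subseteq\prod_jM_{m_j}$ be the unital $C^*$-algebra generated by $\bigoplus_jM_{m_j}$ and the invertible normal elements $a=(a_j)$ and $b=(b_j)$. It is an extension
\[
 0\to\bigoplus_jM_{m_j}\to\cE\to C(\Omega)\to0
\]
with $\Omega\subseteq\Psi\times\Psi$ closed. In particular, $\cE$ is type~I and every path in $\Omega$ is constant. Since $\Omega$ is finite-dimensional, $\cE\otimes\cZ$ has finite nuclear dimension \cite{WZ}. Its subquotients are tensor products of type~I algebras with $\cZ$, so they satisfy the UCT.

Suppose that $B=\cE\otimes C$ has a Cartan subalgebra, with Weyl groupoid $\gpd$. The center of $B$ contains $C(\mathbb N\cup\{\infty\})$, which gives a map $p\colon X\to\mathbb N\cup\{\infty\}$. The fibers are $B_j=M_{m_j}\otimes C$ and $B_\infty=C(\Omega)\otimes C$. Put $\beta=\beta(a|a|\inv,b|b|\inv)\otimes1$. Its image $\beta_\infty$ is a projection over $C(\Omega)\otimes1$.

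By Lemma~\ref{lem:center}, we may apply Proposition~\ref{prop:index} to $\beta_\infty$ with $\epsilon=1/2$, obtaining a projection $\tilde\beta$. For large $j$, the projection $\tilde\beta_j$ is at distance less than $1$ from the spectral projection of $\beta_j$ for $(1/2,\infty)$. So for every tracial state $\tau$ on $B_j$,
\[
 (\tau\otimes\Tr)(\tilde\beta_j-e)=\pm1/m_j .
\]
Since $C$ has a tracial state, $X_j$ carries an invariant probability measure $\mu$. For $\tau=\mu\circ\Phi$, the left-hand side is zero by Proposition~\ref{prop:index}. This contradiction completes the proof.
\end{proof}

\begin{rmk}
We have not determined which virtually nilpotent groups of larger Hirsch length have $C^*$-algebras with Cartan subalgebras. Nor do our arguments decide whether $C^*(G)\otimes\cZ$ has a Cartan subalgebra when $G$ is a triangular Nil group.
\end{rmk}

\end{document}
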